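\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\SoS}{\mathsf{SoS}}
\newcommand{\Caps}{\mathsf{Caps}}
\DeclareMathOperator{\spn}{span}

\title{Sum-of-Squares Lower Bounds for Cap Sets and Roth's Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A cap set is a subset of $\F_3^n$ with no three points on a line. Cap sets have at most $O(2.756^n)$ points, but the semidefinite programs analyzed for this problem give only constant density. We prove that no fixed degree of the Sum-of-Squares (SoS) hierarchy certifies density $o(1)$: the degree-$2k$ relaxation has value at least $2^{-O(k)}3^n$. Hence an SoS proof of any bound $(3-\varepsilon)^n$ needs degree $\Omega_\varepsilon(n)$.

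The proof lifts a genuine random set, which contains many lines, to a pseudo-distribution that contains none. The same method shows that Roth's theorem, Szemer\'edi's theorem, the corners theorem, the density Hales--Jewett theorem and the $(6,3)$-theorem have no SoS proofs of bounded degree. Over $\F_p$ we also determine exactly which families of forbidden affine configurations have a density theorem of bounded degree. They are the families with a member that can be built from a single point by doubling along subspaces and deleting points.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

The Sum-of-Squares (SoS) hierarchy \cite{Par00,Las01} is both a sequence of semidefinite programs and a proof system. Many upper bounds in extremal combinatorics come from its first few levels, including Schrijver's bounds for codes \cite{Sch05} and the computations made with flag algebras \cite{Raz07}. Low degree also suffices for arguments that do not look like semidefinite programming, such as hypercontractive inequalities \cite{BBH12} and forms of the Frankl--R\"odl theorem \cite{KOTZ16}.

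The density theorems of additive combinatorics are a natural next test. Roth \cite{Rot53} proved that a subset of $[N]$ without three-term arithmetic progressions has size $o(N)$. The model case is that of \emph{cap sets}, the subsets of $\F_3^n$ with no distinct $x,y,z$ satisfying $x+y+z=0$. Brown and Buhler \cite{BB82} showed that caps have size $o(3^n)$, and Meshulam \cite{Mes95} obtained $O(3^n/n)$. Ellenberg and Gijswijt \cite{EG17} reached $O(2.756^n)$ by the polynomial method of Croot, Lev and Pach \cite{CLP17}.

Gijswijt \cite[Section 7.1]{Gij05} proposed bounding caps by semidefinite programming. His three-point program turned out to give only the elementary bound of about half the space. This leaves the question of what the higher levels can do.
\begin{quote}
\emph{Does some fixed degree of the SoS hierarchy prove an exponential bound for cap sets, or at least the bound $o(3^n)$?}
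\end{quote}
There are reasons to hope so. Each step of Meshulam's argument is an application of Parseval's identity and Cauchy--Schwarz. Over the integers, Behrend's construction \cite{Beh46} is the usual evidence against a proof by Cauchy--Schwarz alone, since such proofs tend to give polynomial bounds. But in $\F_3^n$ polynomial bounds are true \cite{EG17,FL17}. We show that the answer is nevertheless no.

\subsection{Our Results}

Let $V$ be a finite set, and let $\cF$ be a family of subsets of $V$ that contains $\emptyset$ and is closed under taking subsets. We write $\cF_{\le k}$ for its members of size at most $k$. To search for a large member of $\cF$, take variables $(a_x)_{x\in V}$ with $a_x^2=a_x$ and put $a_U=\prod_{x\in U}a_x$.

\begin{definition}
A \emph{degree-$2k$ pseudo-expectation over $\cF$} is a linear functional $\pE$ on multilinear polynomials of degree at most $2k$ such that
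\begin{enumerate}
\item $\pE[1]=1$;
\item $\pE[a_U]=0$ whenever $U\notin\cF$;
\item the matrix $\big(\pE[a_{S\cup T}]\big)_{|S|,|T|\le k}$ is positive semidefinite (PSD).
\end{enumerate}
It has \emph{density $\alpha$} if $\pE[a_x]\ge\alpha$ for all $x\in V$. The maximum of $\sum_x\pE[a_x]$ over all such functionals is denoted $\SoS_{2k}(\cF)$.
\end{definition}

This is level $k$ of the Lasserre hierarchy. If there is a degree-$2k$ SoS proof that all members of $\cF$ have size at most $m$, then $\SoS_{2k}(\cF)\le m$. Throughout, $k\ge1$.

Our constructions start from a true probability distribution over subsets of $V$. It need not be supported on $\cF$, and has only to satisfy one matrix inequality.

\begin{definition}\label{def:seed}
Let $u:\cF_{\le k}\to\R^J$ for a finite set $J$. A random set $B\subseteq V$ is a \emph{$K$-seed for $u$} if for all real coefficients $(q_S)_{S\in\cF_{\le k}}$,
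\[
\Big\|\sum_S q_S\,u(S)\Big\|^2\le K\cdot\E\Big(\sum_S q_S\one[S\subseteq B]\Big)^2 .
\]
Equivalently, the matrix with entries $K\Pr[S\cup T\subseteq B]-\langle u(S),u(T)\rangle$ is PSD.
\end{definition}

In a $3$-uniform hypergraph on $V$, say that $S$ \emph{blocks} $x$ if there is an edge $\{x,y,z\}$ with $y,z\in S$. The \emph{blocking vector} $\beta(S)\in\{0,1\}^V$ is the indicator of the vertices that $S$ blocks.

\begin{theorem}[Lifting theorem]\label{thm:lift}
Let $\cF$ be the family of independent sets of a $3$-uniform hypergraph. If $B$ is a $K$-seed for $\beta$ on $\cF_{\le k}$, with $K>0$, then
\[
\pE[a_U]=(K+1)^{-|U|}\cdot e^{-\Pr[U\not\subseteq B]}\cdot\one[U\in\cF]
\]
is a degree-$2k$ pseudo-expectation over $\cF$ of density $\frac1{e(K+1)}$.
\end{theorem}

In our applications $K$ depends on $k$ but not on $|V|$.

\paragraph{Cap sets.} Let $\Caps_n$ be the family of cap sets in $\F_3^n$.

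\begin{theorem}[SoS lower bound for cap sets]\label{thm:cap}
For all $n$ and $k$ there is a degree-$2k$ pseudo-expectation over $\Caps_n$ of density $\big(17(k+1)^2\,192^k\big)^{-1}$. In particular
\[
\SoS_{2k}(\Caps_n)\ge\frac{3^n}{17(k+1)^2\,192^k}.
\]
\end{theorem}

So a bound of $o(3^n)$ needs unbounded degree, and a bound of $(3-\varepsilon)^n$ needs degree $\Omega_\varepsilon(n)$. The Ellenberg--Gijswijt bound is not reached at level $k\le n/63$ once $n$ is large. The obstruction remains when the size of the cap is an axiom, which a proof may multiply by squares.

\begin{theorem}[Refutation version]\label{thm:size}
There is an absolute constant $C$ with the following property. For all $n$ and $k$, some degree-$(2k+2)$ pseudo-expectation over $\Caps_n$ satisfies
\[
\pE\Big[q^2\cdot\Big(\sum_x a_x-C^{-k}3^n\Big)\Big]\ge0\qquad\text{whenever }\deg q\le k .
\]
Hence degree-$2k$ SoS cannot refute the existence of a cap of size at least $C^{-k}3^n$.
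\end{theorem}

\paragraph{Roth's theorem and its relatives.} A second seed works in every abelian group of odd order, with an extra logarithm in the exponent.

\begin{theorem}[SoS lower bound for Roth's theorem]\label{thm:roth}
Let $G$ be a finite abelian group of odd order. For every $k$ there is a degree-$2k$ pseudo-expectation of density $(2k)^{-40k}$ over the subsets of $G$ with no nonconstant three-term progression.
\end{theorem}

\begin{corollary}\label{cor:others}
The degree-$2k$ relaxation has value at least
\begin{enumerate}
\item $(2k)^{-40k}N$ for subsets of $[N]$ with no $\ell$-term progression, for each $\ell\ge3$;
\item $(2k)^{-40k}N^2$ for subsets of $[N]^2$ with no corner $(i,j),(i+d,j),(i,j+d)$, $d\ne0$;
\item $2^{-O(k)}3^n$ for subsets of $\{0,1,2\}^n$ with no combinatorial line;
\item $2^{-O(k)}N^2$ for triple systems on $N\ge3$ points in which no six points carry three triples.
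\end{enumerate}
\end{corollary}

The true optima are $o(N)$, $o(N^2)$, $o(3^n)$ and $o(N^2)$ respectively \cite{Sze75,AS74,FK91,RS78}, so none of these theorems has an SoS proof of bounded degree. Likewise, a density bound $\exp(-(\log N)^c)$ of Kelley--Meka type \cite{KM23} needs degree $\Omega((\log N)^c/\log\log N)$.

\paragraph{Affine configurations.} Fix a prime $p$. A \emph{configuration} is a finite set $M$ in an $\F_p$-vector space on which some linear functional, called the \emph{height}, is identically $1$. Subsets of $\F_p^n$ become configurations under $x\mapsto(1,x)$. Two configurations are \emph{isomorphic} if a linear bijection between their spans carries one onto the other. For subsets of $\F_p^n$ this is affine equivalence.

Let $\tau$ be a subspace of $\spn M$. The \emph{double} $M\cup_\tau M$ is the union of the two copies of $M$ in
\[
(\spn M\oplus\spn M)/\{(v,-v):v\in\tau\}.
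\]
Let $\cD$ be the class of configurations isomorphic to a subset of one obtained from a single point by finitely many doublings. Parallelograms and affine cubes lie in $\cD$. Three collinear points do not. Indeed, if a double contains three collinear points, then two lie in the same copy. The third lies in the span of that copy, and hence in that copy too.

For a set $\cP$ of nonempty configurations, let $\cF_n(\cP)$ consist of the subsets of $\F_p^n$ that contain no isomorphic copy of a member of $\cP$. If $\cP\neq\emptyset$, all such sets have size $o(p^n)$ \cite{FK85}. We determine when a fixed degree can prove this.

\begin{theorem}[Dichotomy]\label{thm:dichotomy}
\leavevmode
\begin{enumerate}
\item If some member of $\cP$ lies in $\cD$, then there is a $k$ such that $\SoS_{2k}(\cF_n(\cP))\le p^{1+(1-1/k)n}$ for all $n$.
\item Otherwise, for every $k$ there is $c=c(p,k)>0$ such that $\SoS_{2k}(\cF_n(\cP))\ge c\,p^n$ for all $n$.
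\end{enumerate}
\end{theorem}

Each doubling corresponds to one use of Cauchy--Schwarz. The theorem therefore says that, for these density statements, bounded-degree SoS proves only what a chain of such steps proves.

We do not determine the exact dependence on $k$ in Theorem~\ref{thm:cap}. Level $3^m$ is exact on every $m$-dimensional affine subspace \cite{Lau03}, so \cite{EG17} gives $\SoS_{2k}(\Caps_n)=O(k^{-0.07}3^n)$ for $k\le3^n$. Thus for large $n$ the degree needed to certify density $\alpha$ lies between $\Omega(\log(1/\alpha))$ and $(1/\alpha)^{O(1)}$. Whether degree polynomial in $n$ can give an exponential bound remains open.

\subsection{Related Work}

The closest earlier work is Gijswijt's program for caps \cite{Gij05}. Spectral and semidefinite bounds for independent sets in general hypergraphs were developed by Filmus, Golubev and Lifshitz \cite{FGL21} and by Castro-Silva, de Oliveira Filho, Slot and Vallentin \cite{COSV23}. We know of no earlier result that rules out a bound of $o(3^n)$ for caps at every fixed level.

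Strong SoS lower bounds are known for parity and random constraint systems \cite{Gri01,Sch08}, and for explicit systems built from high-dimensional expanders \cite{DFHT21}. Those instances are sparse and expanding. In the hypergraph of lines of $\F_3^n$, by contrast, every pair of points lies in an edge.

Blekherman, Raymond, Singh and Thomas \cite{BRST20a,BRST20b} found true graph density inequalities with no SoS proof, and used tropicalization to describe what SoS can test. Our use of diagonal dominance in Section~\ref{sec:kernel} is in the same spirit, and the flags there are a linear-algebraic version of Razborov's \cite{Raz07}. Manners \cite{Man21} studies the reach of iterated Cauchy--Schwarz for linear patterns, and Frederickson and Yepremyan \cite{FY23} study polynomial counting bounds for affine configurations. The first part of Theorem~\ref{thm:dichotomy} is the standard argument of this kind.

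We use three further known ideas. Exponentiating a PSD kernel entrywise goes back to Schur and Schoenberg \cite{Sch42}. Section~\ref{sec:extrapolate} uses Richardson extrapolation; polynomial dependence on an inverse size parameter is also the basis of \cite{CGTV24}. Section~\ref{sec:size} enforces an inequality constraint by taking independent copies of a pseudo-expectation, as Kothari and Manohar \cite{KM21} do for coloring.

\subsection{Technical overview}

The obvious candidate is $\pE[a_U]=\rho^{|U|}\one[U\text{ is a cap}]$. It fails because SoS can prove that a dense cap is not Fourier-uniform. A solution has to carry some additive structure, and the seed supplies it.

\paragraph{Removing the edges.} Let $S$ and $T$ be independent sets. Each vertex is either in $S$, blocked by $S$, or neither, and similarly for $T$. The union $S\cup T$ is independent exactly when no vertex is in one set and blocked by the other. So the indicator of independence is a product of $3\times3$ kernels, one for each vertex. These kernels become PSD when two diagonal entries are raised. The entry for ``in'' is raised by lowering $\rho$. The entry for ``blocked'' requires a factor $\exp(b\langle\beta(S),\beta(T)\rangle)$, which is not a function of $S\cup T$. The seed provides a function of $S\cup T$ that dominates the exponent. A very small $b$ suffices, provided that $\rho$ is about $b$.

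\paragraph{Building a seed.} Suppose $B$ contains exactly one point from each pair $\{x+v,x-v\}$. Then $S\subseteq B$ is impossible when $S$ blocks $x$. A seed must have this property for a constant fraction of all $x$ at once, so we pull such a set back from a small random quotient $\F_3^m$. Collisions in the quotient introduce errors. However, all the relevant probabilities are polynomials in $3^{-m}$, and we remove the errors exactly by extrapolating to $3^{-m}=0$. In a general group we use random characters to count the ways in which $x$ is blocked, and then interpolate from the count to its indicator.

\paragraph{General configurations.} Here the vertices are replaced by subspaces $\tau$, and the three states by the isomorphism types of $S$ over $\tau$. A diagonal entry corresponds to a double of $S$. If doubling never creates a forbidden configuration, then no diagonal entry is set to zero, and the diagonal can be made to dominate.

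\section{Lifts of a random set}\label{sec:lift}

We use the Schur product theorem throughout: an entrywise product of PSD matrices is PSD. By the power series, the entrywise exponential of a PSD matrix is PSD as well.

\begin{lemma}\label{lem:general-lift}
Suppose $\cF$ contains all singletons. Let $u:\cF_{\le k}\to\R^J$ and $b,\rho>0$, and suppose that
\[
\Gamma(S,T)=\rho^{|S\cup T|}\,e^{b\langle u(S),u(T)\rangle}\,\one[S\cup T\in\cF]
\]
is a PSD matrix on $\cF_{\le k}$. If $B$ is a $K$-seed for $u$, then
\[
\pE[a_U]=\rho^{|U|}\,e^{-bK\Pr[U\not\subseteq B]}\,\one[U\in\cF]
\]
is a degree-$2k$ pseudo-expectation over $\cF$ of density $\rho e^{-bK}$.
\end{lemma}

\begin{proof}
Only positivity needs checking. The rows indexed by sets outside $\cF$ vanish. The matrix
\[
\Delta(S,T)=K\Pr[S\cup T\subseteq B]-\langle u(S),u(T)\rangle
\]
is PSD on $\cF_{\le k}$, and for $S,T\in\cF_{\le k}$ we have
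\[
\pE[a_{S\cup T}]=e^{-bK}\cdot\Gamma(S,T)\cdot e^{b\Delta(S,T)} .
\]
This is an entrywise product of PSD matrices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
We apply Lemma~\ref{lem:general-lift} with $u=\beta$, $b=1/K$ and $\rho=1/(K+1)$. For an independent set $S$ and a vertex $x$, let $s_x(S)$ be $1$ if $x\in S$, be $2$ if $S$ blocks $x$, and be $0$ otherwise. The first two cases exclude each other because $S$ is independent.

Let $S,T$ be independent. An edge inside $S\cup T$ has two vertices in the same set, say $S$. Its third vertex is blocked by $S$, and so lies in $T$. Conversely, a vertex of $T$ that is blocked by $S$ gives an edge inside $S\cup T$. Thus $S\cup T$ is independent if and only if no $x$ has $\{s_x(S),s_x(T)\}=\{1,2\}$. Since $|S\cup T|=|S|+|T|-|S\cap T|$, we get
\[
\Gamma(S,T)=\rho^{|S|}\rho^{|T|}\prod_{x\in V}\Theta\big(s_x(S),s_x(T)\big),
\qquad
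\Theta=\begin{pmatrix}1&1&1\\1&K+1&0\\1&0&e^{1/K}\end{pmatrix},
\]
where the rows and columns of $\Theta$ are indexed by $0,1,2$. The Schur complement of its top left entry is
\[
\begin{pmatrix}K&-1\\-1&e^{1/K}-1\end{pmatrix},
\]
which is PSD because $K(e^{1/K}-1)\ge1$. Hence $\Theta$ is PSD, and so is $\Gamma$.
\end{proof}

To check that a random set is a seed, we exhibit random variables that read off the coordinates of $u$.

\begin{definition}
A \emph{$K$-test system} for $u$ consists of a random set $B$ and complex random variables $(\zeta_j)_{j\in J}$ on the same probability space such that $\E[\zeta_j\overline{\zeta_{j'}}]=0$ for $j\ne j'$, $\E|\zeta_j|^2\le K$ for all $j$, and
\[
\E\big[\one[S\subseteq B]\,\zeta_j\big]=u_j(S)\qquad\text{for all }j\in J,\ S\in\cF_{\le k}.
\]
\end{definition}

\begin{fact}\label{fact:bessel}
The random set of a $K$-test system is a $K$-seed.
\end{fact}

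\begin{proof}
Let $Q=\sum_Sq_S\one[S\subseteq B]$. Then $\|\sum_Sq_Su(S)\|^2=\sum_j|\E[Q\zeta_j]|^2$, which is at most $K\,\E Q^2$ by Bessel's inequality.
\end{proof}

\section{SoS Lower Bound for Cap Sets}\label{sec:cap}

In this section $V=\F_3^n$ and the edges are the lines. A set $S$ blocks $x$ exactly when $S-x$ contains a pair $\{v,-v\}$ with $v\ne0$.

\subsection{Random antipodal sets}

For $m\ge0$, let $R_m\subseteq\F_3^m$ be the following random set. From each pair $\{v,-v\}$ with $v\neq0$ it contains exactly one element, chosen uniformly, and it contains $0$ with probability $1/2$. All these choices are independent.

\begin{lemma}\label{lem:poly}
Let $Y$ be a finite subset of an $\F_3$-vector space. There is a polynomial $P_Y$ of degree at most $|Y|$ with the following properties. For every $m\ge0$, if $L$ is a uniformly random linear map into $\F_3^m$, independent of $R_m$, then
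\[
\Pr[L(Y)\subseteq R_m]=P_Y(3^{-m}).
\]
Moreover $P_Y(0)=0$ if $Y$ contains a pair $\{v,-v\}$ with $v\ne0$, and $P_Y(0)=2^{-|Y|}$ otherwise.
\end{lemma}

\begin{proof}
Restrict $L$ to $\spn Y$. For a subspace $W\le\spn Y$, put $h(W)=0$ if some $v,v'\in Y$ satisfy $v+v'\in W$ and $v\notin W$. Otherwise put $h(W)=2^{-t}$, where $t$ is the number of cosets of $W$ that meet $Y$. The function $h$ does not depend on $m$, and
\[
\Pr[L(Y)\subseteq R_m\mid L]=h(\ker L).
\]
By M\"obius inversion there is a function $\hat h$ with $h(W)=\sum_{\tau\le W}\hat h(\tau)$ for all $W$. Since $\Pr[\tau\le\ker L]=3^{-m\dim\tau}$, we may take $P_Y(z)=\sum_\tau\hat h(\tau)z^{\dim\tau}$. Its constant term is $\hat h(\{0\})=h(\{0\})$, which has the stated value.
\end{proof}

Let $\pi:\F_3^n\to\F_3^m$ be a uniformly random affine map, independent of $R_m$. Define
\[
B_m=\pi^{-1}(R_m),\qquad \eta_x=1-3^m\,\one[\pi(x)=0].
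\]
The values $\pi(x)$ are uniform and pairwise independent. So the $\eta_x$ are pairwise orthogonal, and $\E\eta_x^2=3^m-1$.

\begin{lemma}\label{lem:constant-term}
For each $x$ and $S$ there is a polynomial $P_{x,S}$ of degree at most $|S|$ such that
\[
\E\big[\one[S\subseteq B_m]\,\eta_x\big]=P_{x,S}(3^{-m})\ \text{ for all }m\ge0,
\qquad P_{x,S}(0)=2^{-|S|}\beta_x(S).
\]
\end{lemma}

\begin{proof}
The expectation equals $\Pr[S\subseteq B_m]-\Pr[S\subseteq B_m\mid\pi(x)=0]$.

For the first term, write $\pi(y)=L(1,y)$ with $L$ a uniform linear map, and apply Lemma~\ref{lem:poly} to $Y=\{1\}\times S$. This set contains no pair $\{v,-v\}$, so the constant term is $2^{-|S|}$.

Conditioned on $\pi(x)=0$, we have $\pi(y)=L'(y-x)$ with $L'$ a uniform linear map. Lemma~\ref{lem:poly} applied to $Y=S-x$ gives the constant term $2^{-|S|}(1-\beta_x(S))$. Subtracting proves the claim.
\end{proof}

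\subsection{Two extrapolations}\label{sec:extrapolate}

We need to evaluate $P_{x,S}$ at $0$, and then to cancel the factor $2^{-|S|}$.

\begin{lemma}\label{lem:weights}
There are real numbers $w_0,\dots,w_k$ and $\ell_0,\dots,\ell_k$ with $|w_m|\le2$ and $\sum_i\ell_i^2\le64^k$ such that every polynomial $P$ of degree at most $k$ satisfies
\[
P(0)=\sum_{m=0}^kw_mP(3^{-m}),\qquad P(2)=\sum_{i=0}^k\ell_iP(i/k).
\]
\end{lemma}

\begin{proof}
Both are Lagrange interpolation formulas. In the first, $w_m=\prod_{j\ne m}(1-3^{j-m})^{-1}$. The factors with $j>m$ have absolute value at most $1$. Those with $j<m$ have product at most $(1-\sum_{t\ge1}3^{-t})^{-1}=2$. In the second,
\[
|\ell_i|=\prod_{j\ne i}\frac{2k-j}{|i-j|}=\frac{k}{2k-i}\binom{2k}{k}\binom ki\le\binom{2k}k\binom ki .
\]
Therefore $\sum_i\ell_i^2\le\binom{2k}k^3\le64^k$.
\end{proof}

\subsection{Wrap-up}

\begin{proof}[Proof of Theorem~\ref{thm:cap}]
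Choose $m$ and $i$ independently and uniformly from $\{0,\dots,k\}$. Sample $\pi$ and $B_m$ as above. Form $B$ by keeping each point of $B_m$ independently with probability $i/k$, and set
\[
\zeta_x=(k+1)^2\,w_m\,\ell_i\,\eta_x .
\]
For $|S|\le k$, Lemmas~\ref{lem:constant-term} and~\ref{lem:weights} give
\[
\E\big[\one[S\subseteq B]\,\zeta_x\big]
=\Big(\sum_i\ell_i(i/k)^{|S|}\Big)\Big(\sum_mw_mP_{x,S}(3^{-m})\Big)
=2^{|S|}\cdot2^{-|S|}\beta_x(S)=\beta_x(S).
\]
The $\zeta_x$ are pairwise orthogonal, since they are so conditionally on $(m,i)$. Finally,
\[
\E\zeta_x^2=(k+1)^2\sum_mw_m^2(3^m-1)\sum_i\ell_i^2\le(k+1)^2\cdot4\cdot\frac{3^{k+1}}2\cdot64^k .
\]
By Fact~\ref{fact:bessel}, $B$ is a $K$-seed for $\beta$ with $K=6(k+1)^2\,192^k$. Theorem~\ref{thm:lift} completes the proof, because $e(K+1)\le17(k+1)^2\,192^k$.
\end{proof}

\subsection{Enforcing the size constraint}\label{sec:size}

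\begin{proof}[Proof of Theorem~\ref{thm:size}]
Let $\alpha=\big(17(k+2)^2\,192^{k+1}\big)^{-1}$, and let $r=2^j$ be the least power of two with $r\ge6k/\alpha$. Then $3^j\le r^2\le C^k$ for an absolute constant $C$. So it suffices to prove the inequality with $3^{n-j}$ in place of $C^{-k}3^n$. If $j>n$, evaluation at a one-point cap does this. Assume $j\le n$.

Theorem~\ref{thm:cap} gives a degree-$(2k+2)$ pseudo-expectation $\pE_0$ over $\Caps_{n-j}$ of density $\alpha$. Place one copy of it on each of the $r$ fibers $\{c\}\times\F_3^{n-j}$ with $c\in\{0,1\}^j$. Set all other variables to zero, and let $\pE$ be the product functional. Its moment matrix is PSD by the Schur product theorem. Since $\{0,1\}^j$ is a cap, every line in the union of the fibers lies in a single fiber. Hence $\pE$ is a pseudo-expectation over $\Caps_n$.

Let $X$ be the average of the variables in a fiber, and let $\mathcal H$ be the space of multilinear polynomials of degree at most $k$ in those variables. Consider the forms
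\[
\langle f,g\rangle=\pE_0[fg],\qquad [f,g]=\pE_0[fgX]
\]
on $\mathcal H$. Both $a_x$ and $1-a_x$ are their own squares, so $0\le[f,f]\le\langle f,f\rangle$. Also $[1,1]\ge\alpha$.

Give $\mathcal H^{\otimes r}$ the product form $\langle\cdot,\cdot\rangle$, with seminorm $\|\cdot\|$. Let $[\cdot,\cdot]_c$ be the product form that uses $[\cdot,\cdot]$ in factor $c$ instead. A polynomial $q$ of degree at most $k$, with the other variables set to zero, is an element of $\mathcal H^{\otimes r}$. It satisfies
\[
\pE[q^2]=\|q\|^2,\qquad \pE\Big[q^2\sum_xa_x\Big]=3^{n-j}\sum_c[q,q]_c .
\]
It remains to show that $\sum_c[q,q]_c\ge\|q\|^2$.

Let $\Pi_c$ apply $f\mapsto\pE_0[f]\cdot1$ in factor $c$. These are commuting self-adjoint projections. Thus $q$ is the orthogonal sum of the components
\[
q_I=\prod_{c\in I}(1-\Pi_c)\prod_{c\notin I}\Pi_c\,q,\qquad I\subseteq\{0,1\}^j .
\]
Each monomial of $q$ involves at most $k$ fibers, so $q_I=0$ for $|I|>k$. It follows that
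\[
\sum_c\|q-\Pi_cq\|^2\le k\|q\|^2,\qquad\sum_c\|\Pi_cq\|^2\ge(r-k)\|q\|^2 .
\]
Since $[\cdot,\cdot]_c$ is PSD,
\[
[q,q]_c\ge\tfrac12[\Pi_cq,\Pi_cq]_c-[q-\Pi_cq,q-\Pi_cq]_c\ge\tfrac\alpha2\|\Pi_cq\|^2-\|q-\Pi_cq\|^2 .
\]
Summing over $c$ gives $\sum_c[q,q]_c\ge\big(\frac{\alpha r}2-\frac{3k}2\big)\|q\|^2\ge\|q\|^2$.
\end{proof}

\section{SoS Lower Bound for Roth's Theorem}\label{sec:roth}

Let $G$ be an abelian group of odd order. Multiplication by $2$ is invertible on $G$, and a nonconstant three-term progression has three distinct terms. These triples are the edges of our hypergraph. Let $r_x(S)$ be the number of solutions of
\[
x=cy+c'z,\qquad (c,c')\in\{(\tfrac12,\tfrac12),(-1,2)\},\qquad y,z\in S,\quad y\ne z .
\]
Then $S$ blocks $x$ exactly when $r_x(S)>0$. Since $(c,c')$ and $y$ determine $z$, we have $r_x(S)\le2|S|$.

\subsection{A test system for the counts}

\begin{fact}\label{fact:legendre}
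There is a real function $\kappa$ on $[0,1]$ with $\int_0^1\kappa^2\le4k^{10}$ such that, for every polynomial $P$ of degree at most $k$, the integral $\int_0^1\kappa P$ is the coefficient of $s^2$ in $P(s)$.
\end{fact}

\begin{proof}
The orthonormal Legendre polynomials on $[0,1]$ are
\[
L_j(s)=\sqrt{2j+1}\,\sum_{i=0}^j(-1)^{i+j}\binom ji\binom{j+i}is^i .
\]
Let $t_j$ be the coefficient of $s^2$ in $L_j$, and put $\kappa=\sum_{j\le k}t_jL_j$. The identity holds for each $P=L_j$ with $j\le k$, and hence for all $P$. As $\binom j2\binom{j+2}2\le j^4$, we have $\sum_jt_j^2\le k^8(k+1)^2\le4k^{10}$.
\end{proof}

\begin{lemma}\label{lem:counts}
The map $S\mapsto(r_x(S))_{x\in G}$ has a $K_0$-test system with $K_0=2^{16}k^{10}$.
\end{lemma}

\begin{proof}
Choose independently and uniformly one of the two pairs $(c,c')$, a character $\chi$ of $G$, two points $\omega,\omega'$ of the unit circle, and a number $s\in[0,1]$. Put
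\[
h(y)=\tfrac12+\tfrac14\operatorname{Re}\big(\omega\chi(cy)\big)+\tfrac14\operatorname{Re}\big(\omega'\chi(c'y)\big)\in[0,1].
\]
Let $B$ contain each $y$ independently with probability $1-sh(y)$, and set
\[
\zeta_x=128\,\kappa(s)\,\overline{\omega\omega'\chi(x)} .
\]
Averaging over $\chi$ shows that the $\zeta_x$ are pairwise orthogonal. Fact~\ref{fact:legendre} gives $\E|\zeta_x|^2\le K_0$.

Let $|S|\le k$. We average over $B$ and $s$ first, and then over $\omega$ and $\omega'$:
\begin{align*}
\int_0^1\kappa(s)\prod_{y\in S}(1-sh(y))\,ds&=\sum_{\{y,z\}\subseteq S,\ y\ne z}h(y)h(z),\\
\E_{\omega,\omega'}\big[h(y)h(z)\,\overline{\omega\omega'}\big]&=\tfrac1{64}\big(\chi(cy+c'z)+\chi(cz+c'y)\big).
\end{align*}
Multiplying by $128\,\overline{\chi(x)}$ and averaging over $\chi$ gives twice the number of ordered pairs of distinct $y,z\in S$ with $cy+c'z=x$. The average of this over the two pairs $(c,c')$ is $r_x(S)$.
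\end{proof}

\subsection{From counts to indicators}

\begin{lemma}\label{lem:indicator}
The blocking vector $\beta$ has a $K$-test system with $K=(2k)^3K_0^{2k}$.
\end{lemma}

\begin{proof}
For $r\in\{0,\dots,2k\}$ we have
\[
\one[r>0]=1-\prod_{i=1}^{2k}\Big(1-\frac ri\Big)=\sum_{j=1}^{2k}\gamma_jr^j,
\qquad\text{where}\quad\sum_j|\gamma_j|=\prod_{i=1}^{2k}\Big(1+\frac1i\Big)-1=2k .
\]
Choose $j$ uniformly from $\{1,\dots,2k\}$, and take $j$ independent copies $(B^{(i)},\zeta^{(i)})$ of the system in Lemma~\ref{lem:counts}. Put
\[
B=\bigcap_{i\le j}B^{(i)},\qquad\zeta_x=2k\,\gamma_j\prod_{i\le j}\zeta^{(i)}_x .
\]
By independence, $\E[\one[S\subseteq B]\zeta_x]=\sum_j\gamma_jr_x(S)^j=\beta_x(S)$. The $\zeta_x$ are pairwise orthogonal because $j\ge1$. Finally, $\E|\zeta_x|^2\le2k\sum_j\gamma_j^2K_0^j\le K$.
\end{proof}

\subsection{Wrap-up}

\begin{proof}[Proof of Theorem~\ref{thm:roth}]
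Since $K_0\le(2k)^{16}$, the constant in Lemma~\ref{lem:indicator} satisfies $K\le(2k)^{35k}$. Hence $e(K+1)\le(2k)^{40k}$. Now apply Fact~\ref{fact:bessel} and Theorem~\ref{thm:lift}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:others}]
Suppose that $f:V'\to V$ maps every set outside $\cF'$ to a set outside $\cF$. Then the substitution $a_v\mapsto a_{f(v)}$ turns a pseudo-expectation over $\cF$ into one over $\cF'$, with the same degree and density.

For (1) and (2), take an odd $M\ge N$ and apply Theorem~\ref{thm:roth} to $\Z_M$. Use $f(i)=i$ for (1) and $f(i,j)=i-j$ for (2). The image of a corner is a progression $t-d,t,t+d$ with $d\ne0$ in $\Z_M$.

For (3), every combinatorial line is a line of $\F_3^n$, so Theorem~\ref{thm:cap} applies.

For (4), we use the construction of Ruzsa and Szemer\'edi \cite{RS78}. Choose $n$ with $N/9<3^n\le N/3$, and place three disjoint copies of $\F_3^n$ among the $N$ points. Let $V'$ consist of the $9^n$ triples $(x,x+d,x+2d)$ with one point in each copy. Let $f$ send such a triple to $d$, and set the variables of all other triples to zero.

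Two distinct triples of $V'$ share at most one point. So three of them span at most six points only if they meet pairwise in three distinct points. These points lie in different copies, since any two of them lie in a common triple. Call them $v_1,v_2,v_3$ in the order of the copies. The differences $d,d',d''$ of the three triples then satisfy
\[
v_2-v_1=d,\qquad v_3-v_2=d',\qquad v_3-v_1=2d'' .
\]
Thus $d+d'=2d''$. The differences are not all equal, as otherwise the three triples would coincide. So they form a line in $\F_3^n$, and Theorem~\ref{thm:cap} gives the value $2^{-O(k)}9^n=2^{-O(k)}N^2$.
\end{proof}

\section{A Dichotomy for Affine Configurations}\label{sec:dichotomy}

We identify $\F_p^n$ with $V=\{1\}\times\F_p^n\subseteq\F_p^{n+1}$. For $S,T\subseteq V$ and a subspace $\tau\le\spn S\cap\spn T$, define $S\cup_\tau T$ as the union of the images of $S$ and $T$ in
\[
(\spn S\oplus\spn T)/\{(v,-v):v\in\tau\}.
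\]
If $\tau=\spn S\cap\spn T$, then $S\cup_\tau T$ is isomorphic to $S\cup T$.

The class $\cD$ is closed under taking subsets. It is also closed under doubling: if $M\subseteq M'$ and $\tau\le\spn M$, then $M\cup_\tau M$ embeds in $M'\cup_\tau M'$.

\subsection{The upper bound}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}(1)]
Let $M_0$ be a point and $M_{i+1}=M_i\cup_{\tau_i}M_i$, and suppose that $M_j$ contains a copy of a member of $\cP$. Put $k=2^j$, so that $|M_i|\le k$ for $i\le j$. Let $\pE$ be a degree-$2k$ pseudo-expectation over $\cF_n(\cP)$.

Let $L$ be a uniformly random linear map from $\spn M_i$ to $\F_p^n$, and let $\varphi(v)=(\operatorname{height}(v),Lv)$. Define
\[
t_i=\E_L\,\pE[a_{\varphi(M_i)}].
\]
Then $t_0=p^{-n}\sum_x\pE[a_x]$. For $M_{i+1}$, condition on $L|_{\tau_i}$. The restrictions of $L$ to the two copies of $\spn M_i$ are then independent and identically distributed. Writing $P=\E_L[a_{\varphi(M_i)}\mid L|_{\tau_i}]$, a polynomial of degree at most $k$, we obtain
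\[
t_{i+1}=\E\,\pE[P^2]\ge\E\,(\pE[P])^2\ge t_i^2 .
\]
If $L$ is injective on $\spn M_j$, then $\pE[a_{\varphi(M_j)}]=0$. The probability that it is not injective is at most $p^{k-n}$. Moreover $0\le\pE[a_U]\le1$ for $|U|\le k$, because $\pE[a_U]=\pE[a_U^2]\ge\pE[a_U]^2$. Hence $t_0^k\le t_j\le p^{k-n}$, which is the claimed bound.
\end{proof}

\subsection{Flags and a PSD kernel}\label{sec:kernel}

From now on, $\cF$ is the family of subsets of $V$ that lie in $\cD$. All constants depend on $p$ and $k$ but not on $n$.

Let $\tau\le\F_p^{n+1}$ have dimension at most $k$. Consider the sets $S\in\cF_{\le k}$ with $\tau\le\spn S$. Write $S\sim_\tau T$ if some linear bijection $\spn S\to\spn T$ fixes $\tau$ pointwise and carries $S$ onto $T$. An equivalence class $[S]_\tau$ is called a \emph{$\tau$-flag}. It is determined by the linear dependencies among a fixed basis of $\tau$ and the elements of $S$, so the number of $\tau$-flags is bounded by a constant. For $\tau'\le\tau$, the flag $[S]_\tau$ determines $[S]_{\tau'}$.

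Let $J$ be the set of pairs $(\tau,\Phi)$ with $\Phi$ a $\tau$-flag, and define
\[
u_{\tau,\Phi}(S)=\one\big[\tau\le\spn S\text{ and }[S]_\tau=\Phi\big].
\]

\begin{lemma}\label{lem:kernel}
There is a constant $\lambda>1$ such that $\Gamma(S,T)=\lambda^{\langle u(S),u(T)\rangle}\,\one[S\cup T\in\cF]$ is PSD on $\cF_{\le k}$.
\end{lemma}

\begin{proof}
For $\tau\le\spn S\cap\spn T$, define
\begin{align*}
\Gamma_\tau(S,T)&=\lambda^{\#\{\tau'\le\tau\,:\,S\sim_{\tau'}T\}}\,\one[S\cup_\tau T\in\cD],\\
C_\tau(S,T)&=\sum_{\tau'\le\tau}\mu(\tau',\tau)\,\Gamma_{\tau'}(S,T),
\end{align*}
where $\mu$ is the M\"obius function of the lattice of subspaces. Both quantities are symmetric and depend only on $[S]_\tau$ and $[T]_\tau$. With $\sigma=\spn S\cap\spn T$, M\"obius inversion gives
\[
\Gamma(S,T)=\Gamma_\sigma(S,T)=\sum_{\tau\le\sigma}C_\tau(S,T)
=\sum_\tau\sum_{\Phi,\Phi'}u_{\tau,\Phi}(S)\,C_\tau(\Phi,\Phi')\,u_{\tau,\Phi'}(T).
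\]
So it is enough to show that each $C_\tau$ is PSD as a matrix indexed by $\tau$-flags.

Let $t$ be the number of subspaces of $\tau$. Since $\cD$ is closed under doubling, every diagonal entry of $\Gamma_\tau$ equals $\lambda^t$. Its off-diagonal entries lie in $[0,\lambda^{t-1}]$, because $\tau'=\tau$ is then not counted. For $\tau'<\tau$, all entries of $\Gamma_{\tau'}$ also lie in $[0,\lambda^{t-1}]$. Therefore $C_\tau$ differs from $\lambda^tI$ by $O(\lambda^{t-1})$ in each entry. The size of $C_\tau$ and the implied constant are bounded in terms of $p$ and $k$. So $C_\tau$ is diagonally dominant for a large enough constant $\lambda$.
\end{proof}

\subsection{A seed for flags}

Let $\pi=(\pi_1,\dots,\pi_{2k}):\F_p^{n+1}\to\F_p^{2k}$ be a uniformly random linear map, and write $e_p(t)=e^{2\pi\mathrm it/p}$. For each subspace $\tau$ of dimension $d\le k$, fix a basis $g_1,\dots,g_d$ and put
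\[
\chi_\tau(\pi)=e_p\Big(\sum_{i\le d}\pi_i(g_i)\Big).
\]
Distinct subspaces give distinct characters of the additive group of linear maps. Hence the $\chi_\tau$ are orthonormal.

For $S\in\cF_{\le k}$, define a vector $v_{\tau,S}$, indexed by the subsets $Y\subseteq\F_p^{2k}$, by
\[
v_{\tau,S}(Y)=\E_\pi\big[\one[\pi(S)=Y]\,\chi_\tau(\pi)\big].
\]
If some $g_i$ lies outside $\spn S$, then $\pi_i(g_i)$ is uniform given $\pi|_{\spn S}$ and the other coordinates of $\pi$. In that case $v_{\tau,S}=0$. If instead $\tau\le\spn S$, then $v_{\tau,S}$ depends only on $\Phi=[S]_\tau$, and we denote it by $v_{\tau,\Phi}$.

\begin{lemma}\label{lem:independent}
There is a constant $c_2>0$ such that, for every $\tau$ and all real coefficients $(q_\Phi)$ indexed by $\tau$-flags,
\[
\Big\|\sum_\Phi q_\Phi v_{\tau,\Phi}\Big\|^2\ge c_2\sum_\Phi q_\Phi^2 .
\]
\end{lemma}

\begin{proof}
Each entry of $v_{\tau,\Phi}$ is an average of at most $p^{2k^2}$ numbers, each of which is $0$ or a $p$-th root of unity. The length and the number of the vectors are bounded. So only finitely many families $(v_{\tau,\Phi})_\Phi$ arise as $n$ and $\tau$ vary, and it suffices to prove that each is linearly independent.

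Suppose that $\sum_\Phi q_\Phi v_{\tau,\Phi}=0$ with some $q_\Phi\ne0$. Fix a representative $T_\Phi$ of each flag. Among the representatives with $q_\Phi\ne0$, let $S$ be one whose span $W$ has the largest dimension.

Let $\iota:W\to\F_p^{2k}$ be any injective linear map, and evaluate the relation at $Y=\iota(S)$. Let $q_\Phi\ne0$. By the maximality of $\dim W$, the linear maps on $\spn T_\Phi$ that send $T_\Phi$ onto $Y$ are exactly the maps $\iota\circ\gamma$, where $\gamma:\spn T_\Phi\to W$ is a linear bijection with $\gamma(T_\Phi)=S$. Each occurs with probability $p^{-2k\dim W}$. Therefore
\[
\sum_\Phi q_\Phi\sum_\gamma e_p\Big(\sum_{i\le d}\iota_i(\gamma g_i)\Big)=0 .
\]
Group the terms according to the tuple $h=(\gamma g_1,\dots,\gamma g_d)\in W^d$. This tuple determines $\Phi$. Indeed, if $(\Phi,\gamma)$ and $(\Phi',\gamma')$ give the same tuple, then $\gamma'^{-1}\gamma$ shows that $T_\Phi\sim_\tau T_{\Phi'}$. We obtain
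\[
\sum_{h\in W^d}A_h\,e_p\Big(\sum_{i\le d}\iota_i(h_i)\Big)=0,
\]
where the coefficients $A_h$ do not depend on $\iota$. For $h=(g_1,\dots,g_d)$, the coefficient $A_h$ is a positive integer multiple of $q_{[S]_\tau}$, and so is nonzero.

On the other hand, $\iota_1,\dots,\iota_d$ can be arbitrary functionals on $W$, since the remaining $2k-d\ge k$ coordinates can be chosen to make $\iota$ injective. Linear independence of characters now forces every $A_h$ to vanish, a contradiction.
\end{proof}

\begin{lemma}\label{lem:flag-seed}
Let $R$ be a uniformly random subset of $\F_p^{2k}$, independent of $\pi$. Then $B=V\cap\pi^{-1}(R)$ is a $K$-seed for $u$, for some constant $K$.
\end{lemma}

\begin{proof}
Given coefficients $(q_S)$, put $Q_Y(\pi)=\sum_{S:\pi(S)=Y}q_S$. Then
\[
Q:=\sum_Sq_S\one[S\subseteq B]=\sum_YQ_Y(\pi)\,\one[Y\subseteq R].
\]
The functions $R\mapsto\one[Y\subseteq R]$ are linearly independent, so the least eigenvalue $c_1$ of their Gram matrix is a positive constant. By this bound, Bessel's inequality and Lemma~\ref{lem:independent},
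\begin{align*}
\E Q^2&\ge c_1\sum_Y\E_\pi Q_Y^2
\ \ge\ c_1\sum_\tau\sum_Y\big|\E_\pi[Q_Y\chi_\tau]\big|^2\\
&=c_1\sum_\tau\Big\|\sum_\Phi\Big(\sum_Sq_Su_{\tau,\Phi}(S)\Big)v_{\tau,\Phi}\Big\|^2
\ \ge\ c_1c_2\Big\|\sum_Sq_Su(S)\Big\|^2 .
\end{align*}
So we may take $K=1/(c_1c_2)$.
\end{proof}

\subsection{Wrap-up}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}(2)]
By Lemmas~\ref{lem:kernel} and~\ref{lem:flag-seed}, we can apply Lemma~\ref{lem:general-lift} with $\rho=1$ and $b=\log\lambda$. This gives a degree-$2k$ pseudo-expectation over $\cF$ of density $\lambda^{-K}$, a positive constant depending only on $p$ and $k$. No member of $\cP$ lies in $\cD$, and $\cD$ is closed under subsets. Hence $\cF\subseteq\cF_n(\cP)$, and the same functional is a pseudo-expectation over $\cF_n(\cP)$. Its value is at least $\lambda^{-K}p^n$.
\end{proof}

\end{document}
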